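\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{question}{Question}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lm}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}
\newtheorem{remark}[defn]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\HH}{\wt{\operatorname{Homeo}}_+(S^1)}

\begin{document}

\title[Quasimorphisms, flows and slitherings]{Quasimorphisms, flows and slitherings for manifolds of dimension at least seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed smooth manifold of dimension at least $7$.

(a) Let $\varphi$ be a nonzero homogeneous quasimorphism of $\pi_1(M)$. We prove that $M$ has a flow along which $\varphi$ increases linearly if and only if three conditions hold: a connectivity condition on the half-spaces of $\varphi$, the vanishing of Novikov homology, and the vanishing of a torsion. This extends the fibering theorems of Farrell and Latour from homomorphisms to quasimorphisms.

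(b) Let $\rho$ be an action of $\pi_1(M)$ on $\R$ that commutes with the unit translation. Then $\rho$ is the holonomy of a slithering of $M$ with a regulating flow if and only if its translation number satisfies the three conditions. In particular, this depends only on the simple homotopy type of $M$.

(c) The action $\rho$ is the holonomy of a slithering of $M\times S^3$ if and only if its translation number satisfies the first two conditions.
\end{abstract}

\maketitle

\section{Introduction}

We write $M$ for a closed connected smooth $n$-manifold, $\wt M$ for its universal cover, and $G$ for the group of deck transformations. Vector fields are smooth. The flow of a vector field on $M$ and its lift to $\wt M$ are both denoted by $\psi_t$.

Stallings determined which $3$-manifolds fiber over the circle in [St]. For $n\geqslant 6$ the problem was solved by Browder and Levine when $G=\Z$ ([BL]), and by Farrell and Siebenmann in general ([Fa], [Si]). Latour ([La]) extended the solution to arbitrary homomorphisms $G\to\R$, with nonsingular closed $1$-forms in place of fibrations. His criterion uses Novikov homology; see also [P], [R].

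In [T], Thurston introduced a non-abelian version of fibering. Let $\HH$ be the group of increasing homeomorphisms of $\R$ that commute with $x\mapsto x+1$.

\begin{defn}\rm
Let $\rho:G\to\HH$ be a homomorphism. A \emph{slithering} of $M$ with \emph{holonomy} $\rho$ is a $\rho$-equivariant topological fiber bundle projection $f:\wt M\to\R$. It is \emph{regulated} if there is a vector field on $M$ such that $t\mapsto f(\psi_ty)$ is an increasing homeomorphism of $\R$ for every $y\in\wt M$.
\end{defn}

The fibers of a slithering descend to an $\R$-covered $C^0$ foliation of $M$. Fibrations over the circle correspond to actions by integer translations. In dimension three, Thurston asked when an action of $G$ on $\R$ can be matched by a foliation with a transverse $(G,\R)$ structure ([Cal, Question 8.1]). We consider the corresponding problem for slitherings in high dimensions.

\begin{question}\label{question}
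Given $M$ and $\rho$, when does $M$ have a slithering with holonomy $\rho$?
\end{question}

A manifold that slithers can have $H^1(M;\R)=0$. Then there is no closed $1$-form to simplify and no non-separating hypersurface to cut along. What remains of the cohomology class is the translation number $\operatorname{rot}\circ\rho$. This is a \emph{homogeneous quasimorphism}, that is, a function $\varphi:G\to\R$ with $\varphi(g^m)=m\varphi(g)$ for $m\in\Z$, and with
\[
|\varphi(gh)-\varphi(g)-\varphi(h)|\leqslant\delta
\]
for some constant $\delta$.

Parts of fibering theory have already been carried over to quasimorphisms. Heuer and Kielak defined Bieri--Neumann--Strebel invariants and Novikov homology for them ([HK]). Calegari and Loukidou ([CL]) and Heim and Thomas ([HT]) studied quasimorphisms with coarsely connected level sets in dimension three. We know of no earlier existence theorem in high dimensions when $\varphi$ is not a homomorphism.

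\begin{defn}\rm\label{positive field}
Let $\varphi$ be a nonzero homogeneous quasimorphism of $G$. A \emph{height function} is a continuous $F:\wt M\to\R$ such that $F(gy)-F(y)-\varphi(g)$ is bounded on $G\times\wt M$. A vector field on $M$ is \emph{$\varphi$-positive} if there are $c>0$ and $C$ with
\begin{equation}\label{linear}
F(\psi_ty)-F(y)\geqslant ct-C\qquad(y\in\wt M,\ t\geqslant0).
\end{equation}
\end{defn}

Such a field has no zeros, and its orbits lift to uniform quasigeodesics. The \emph{Novikov ring} $\Lambda_\varphi$ consists of the formal sums $\sum n_gg$, $n_g\in\Z$, whose support meets every set $\{\varphi\leqslant K\}$ in a finite set. Let $C_*(\wt M)$ be the cellular chain complex of a finite cell structure on $M$, lifted to $\wt M$.

\begin{defn}\rm\label{tame}
We call $\varphi$ \emph{tame} on $M$ if the following hold for both signs.

(T1) For every $a$ there is $b\geqslant a$ such that every map of $S^0$ or $S^1$ into $\{\pm F\geqslant b\}$ is null-homotopic in $\{\pm F\geqslant a\}$.

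(T2) The complex $\Lambda_{\pm\varphi}\otimes_{\Z G}C_*(\wt M)$ is acyclic.
\end{defn}

Condition (T1) is modeled on the second geometric invariant of a group (cf. [BR]). When (T2) holds, there is a torsion $\tau(M,\varphi)$ in a quotient $\Wh(G,\varphi)$ of $K_1(\Lambda_\varphi)$; see Subsection \ref{torsion}. Our first result is the fibering theorem for quasimorphisms.

\begin{thm}\label{main}
Let $\varphi$ be a nonzero homogeneous quasimorphism of $G$.

(a) If $M$ has a $\varphi$-positive vector field, then $\varphi$ is tame on $M$ and $\tau(M,\varphi)=0$.

(b) If $n\geqslant7$, the converse holds.
\end{thm}

\subsection{Slitherings}

For $n\geqslant7$, the next theorem answers Question \ref{question} for regulated slitherings. It also answers the question for all slitherings after multiplication by a sphere.

\begin{thm}\label{slither}
Let $\rho:G\to\HH$ be a homomorphism and let $\varphi=\operatorname{rot}\circ\rho$.

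(a) Suppose $n\geqslant7$. Then $M$ has a regulated slithering with holonomy $\rho$ if and only if $\varphi$ is nonzero and tame on $M$ and $\tau(M,\varphi)=0$.

(b) If $M$ has a slithering with holonomy $\rho$, then $\varphi$ is nonzero and tame on $M$.

(c) Let $k\geqslant3$ be odd, with $n+k\geqslant7$. Then $M\times S^k$ has a slithering with holonomy $\rho$ if and only if $\varphi$ is nonzero and tame on $M$.
\end{thm}

Tameness is a homotopy invariant, and the torsion is a simple homotopy invariant. Therefore:

\begin{cor}\label{invariance}
For $n\geqslant7$, the existence of a $\varphi$-positive vector field is an invariant of simple homotopy type. So is the existence of a regulated slithering with holonomy $\rho$.
\end{cor}

For example, let $N$ be the Brieskorn homology sphere $\Sigma(2,3,7)$. Its group is a lattice in $\wt{\mathrm{PSL}}_2(\R)\subseteq\HH$, and its Seifert flow is positive for the translation number. If $X$ is closed and simply connected with $\dim X\geqslant4$, then every closed smooth manifold simple homotopy equivalent to $N\times X$ slithers. None of these manifolds fibers over the circle.

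\begin{remark}\rm
(a) If $\varphi$ is a homomorphism, a $\varphi$-positive field exists exactly when $\varphi$ is represented by a nonsingular closed $1$-form, by the averaging argument of [Sc]. In this case Theorem \ref{main} is a form of Latour's theorem.

(b) We leave three cases open. Latour's theorem includes $n=6$, and our proof does not. We do not show that the torsion obstructs slitherings that are not regulated. We also do not treat actions on $\R$ that commute with no translation.
\end{remark}

\subsection{Organization}

Section \ref{prelim} sets up the algebra and recalls the handle moves that we need. In Section \ref{blocks} we show that a cobordism with handles of two adjacent indices carries a positive flow if its intersection pattern is positive. In Section \ref{existence} we cut $M$ into such cobordisms, which proves Theorem \ref{main} (b). We prove Theorem \ref{main} (a) in Section \ref{necessity} and Theorem \ref{slither} in Section \ref{slitherings}.

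\section{Preliminaries}\label{prelim}

\subsection{Conventions}

We give $M$ a Riemannian metric and lift it to $\wt M$. We fix a compactly supported continuous function $\beta\geqslant0$ on $\wt M$ with $\sum_g\beta(g^{-1}y)=1$ for all $y$. Until Section \ref{slitherings}, $\varphi$ is a fixed nonzero homogeneous quasimorphism and $\Lambda=\Lambda_\varphi$.

\begin{fact}\rm
Height functions exist, and any two differ by a bounded function. For a height function $F$, the difference $|F(y)-F(y')|$ is bounded in terms of $d(y,y')$.
\end{fact}
\begin{proof}
Take $F(y)=\sum_g\beta(g^{-1}y)\varphi(g)$. For the other two statements, translate $y$ into a fixed compact set.
\end{proof}

Thus Definitions \ref{positive field} and \ref{tame} do not depend on $F$. We fix one $F$.

\subsection{Positive matrices and torsion}\label{torsion}

For a matrix $A$ over $\Lambda$, let $v(A)$ be the least value of $\varphi$ on the supports of its entries, with $v(0)=\infty$. Then
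\[
v(AB)\geqslant v(A)+v(B)-\delta .
\]
So multiplication is continuous for the topology defined by $v$. The subring $\Z G$ is dense, since a series is the limit of its finite truncations. The coefficient of $1\in G$ is a trace on $\Lambda$, so invertible matrices over $\Lambda$ are square. Modules are left modules, and the $i$th row of a matrix records the image of the $i$th basis element.

\begin{defn}\rm
Consider a directed graph with finitely many vertices whose edges are labeled by elements of $G$. It is \emph{positive} if there are $c>0$ and $C\geqslant0$ such that
\[
\varphi(g_1\cdots g_m)\geqslant cm-C
\]
for the successive labels $g_1,\dots,g_m$ of every directed path. A square matrix $L$ over $\Lambda$ has a graph with an edge $i\to j$ labeled $g$ for every $g$ in the support of $L_{ij}$. We call $L$ \emph{positive} if this graph is positive.
\end{defn}

In a positive graph the labels along a nonempty closed path never multiply to $1$, since the path can be repeated.

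\begin{lm}\label{matrices}
(a) A graph whose labels all satisfy $\varphi(g)\geqslant\delta+1$ is positive.

(b) If $L$ is positive and $v(E)$ is large enough, then $L+E$ is positive.

(c) If $L$ is positive, then $I-L$ is invertible, and $(I-L)^{-1}=I-L'$ with $L'$ positive.
\end{lm}
\begin{proof}
Part (a) follows from the definition of $\delta$.

For (b), a path of length $m$ in the graph of $L+E$ consists of $s$ edges of $E$ and $s+1$ possibly empty paths of $L$. The value of $\varphi$ on its product is at least
\[
c(m-s)-(s+1)C+s\,v(E)-2s\delta .
\]
This is at least $cm-C$ when $v(E)\geqslant c+C+2\delta$.

For (c), we have $v(L^m)\to\infty$, so we may take $L'=-\sum_{m\geqslant1}L^m$. A path of length $m$ for $L'$ has the same product as a path of length at least $m$ for $L$.
\end{proof}

\begin{defn}\rm
Let $\Wh(G,\varphi)$ be the quotient of $K_1(\Lambda)$ by the subgroup generated by all classes $[\pm g]$, $g\in G$, and all classes $[I-L]$ with $L$ positive. If $\Lambda\otimes C_*(\wt M)$ is acyclic, $\tau(M,\varphi)\in\Wh(G,\varphi)$ denotes its torsion with respect to a basis of lifted cells.
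\end{defn}

A simple homotopy equivalence does not change this torsion. By the topological invariance of Whitehead torsion ([Ch]), it can be computed from any triangulation or handle decomposition of $M$. A block sum of positive matrices is positive. Together with Lemma \ref{matrices} (c), this shows that every element of the subgroup that we divided out has the form
\begin{equation}\label{form}
[\pm g]+[I-L],\qquad L\text{ positive}.
\end{equation}

\begin{lm}\label{elimination}
Let $C_*$ be a finite based free complex over $\Lambda$. Suppose that the bases are partitioned so that $C_j=A_j\oplus B_j$, and that each component $B_j\to A_{j-1}$ of the differential has matrix $I-L_j$ with $L_j$ positive. Then $C_*$ is acyclic and its torsion in $\Wh(G,\varphi)$ is zero.
\end{lm}
\begin{proof}
The basis of $B_j$ and the boundaries of the basis elements of $B_{j+1}$ form a new basis of $C_j$. The change of basis is block triangular with diagonal blocks $I$ and $I-L_{j+1}$. In the new bases, $C_*$ is a sum of complexes $\Lambda\xrightarrow{1}\Lambda$.
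\end{proof}

\subsection{Handles}

We pass freely between handle decompositions and Morse functions with gradient-like fields. Handles are attached in order of increasing index. A \emph{level} is the boundary of the union of an initial segment of the handles. We use three standard moves from the proof of the $s$-cobordism theorem ([K], [Lu, Chapter 1], [M]).

(H1) Let $S$ be the boundary of an embedded $j$-disk in a level $N$. A collar of $N$ can be decomposed into a $j$-handle attached along $S$ and a $(j+1)$-handle. The core of the $j$-handle is homotopic to the disk relative to $S$.

(H2) Let $2\leqslant j\leqslant n-2$, and suppose that the level carrying the $j$-handles is connected with fundamental group $G$. Sliding a $j$-handle $q$ over another one $q'$ replaces the basis element $q$ of the handle chain complex by $q\pm gq'$, for any prescribed sign and $g\in G$.

(H3) Let $3\leqslant k\leqslant n-4$, and suppose that the level between the $k$-handles and the $(k+1)$-handles is connected with fundamental group $G$. The attaching spheres of the $(k+1)$-handles can be isotoped so that, in $\wt M$, each attaching sphere meets each belt sphere of a $k$-handle transversely in points of a single sign. This is the Whitney trick. Both families of spheres have codimension at least $3$, so the Whitney disks can avoid all the other spheres.

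\section{Constructing a flow from positive blocks}\label{blocks}

\begin{defn}\rm
A \emph{block} is a cobordism $B\subseteq M$ of codimension zero, built on a collar of its lower boundary from $k$-handles $p_1,\dots,p_r$ and $(k+1)$-handles $q_1,\dots,q_r$. We require the attaching spheres of the $q_i$ to be transverse to the belt spheres of the $p_j$.

Choose lifts $\wt p_i,\wt q_i$ to $\wt M$. A point where the attaching sphere of $\wt q_i$ meets the belt sphere of $g\wt p_j$ defines an edge $i\to j$ labeled $g$. The block is \emph{positive} if the lifts can be chosen so that every vertex $i$ has a distinguished edge $i\to i$ labeled $1$, and the remaining edges form a positive graph.
\end{defn}

\begin{remark}\rm\label{block facts}
(a) With suitable orientations, the differential of a positive block is $I-L$ with $L$ positive. So its chain complex relative to the lower boundary is acyclic over $\Lambda$, with zero torsion.

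(b) Turning a block upside down reverses the edges and inverts the labels. Thus it exchanges blocks that are positive for $-\varphi$ with blocks that are positive for $\varphi$.
\end{remark}

We now cancel the distinguished intersections. The other intersections turn into recurrence of the flow. This way of passing from a pair of indices to a nonsingular flow is familiar from round handles and Smale flows ([A], [Fr]).

\begin{prop}\label{cancel}
A positive block $B$ carries a vector field that is a descending gradient-like field near $\partial B$ and satisfies \eqref{linear} along all orbit segments contained in $B$.
\end{prop}
\begin{proof}
Take a Morse function $h$ and a descending gradient-like field $\xi$ that realize the handles, and write $p_i,q_i$ also for the critical points. The edges correspond to the orbits from the $q_i$ to the $p_j$. Let $\gamma_i$ be the closure of the orbit corresponding to the $i$th distinguished edge.

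We may assume that $\gamma_i$ has a neighborhood with coordinates $(s,y,z)\in\R\times\R^k\times\R^{n-k-1}$ in which
\[
\gamma_i=[0,1]\times\{0\}\times\{0\},\qquad \xi=(u(s),y,-z),
\]
where $u>0$ on $(0,1)$ and $u<0$ outside $[0,1]$. This is the normal form used in the proof of [M, Theorem 5.4]. It is obtained by an isotopy of the middle level that is supported near the one intersection point and creates no new intersection ([M, Theorem 5.6]). So the other connecting orbits are unchanged.

Choose disjoint compact balls $U_i$ in these charts with $\gamma_i\subseteq\operatorname{Int}U_i$. Let $\wt U_i$ be the lift containing $\wt p_i$ and $\wt q_i$. We claim that sufficiently small open neighborhoods $U_i'\subseteq\operatorname{Int}U_i$ of the $\gamma_i$ have the following property.

$(*)$ If a $\xi$-orbit segment in $\wt M$ runs from the closure of $\wt U_i'$ to the closure of $g\wt U_j'$ and meets $\partial\wt U_i$, then there is a non-distinguished edge $i\to j$ labeled $g$.

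Suppose not, and shrink the $U_i'$. A subsequence of the offending segments converges to a broken orbit from a point of $\gamma_i$ to a point of $\gamma_j$, passing through a point $w\in\partial U_i$. The $\gamma_l$ are invariant and do not contain $w$. So the broken orbit passes through a critical point both before and after $w$. Every nonconstant orbit between critical points goes from index $k+1$ to index $k$. Hence $w$ lies on a non-distinguished orbit from $q_i$ to $p_j$. The convergence is uniform as unparametrized paths, so this orbit has label $g$ for all late terms of the subsequence. This is a contradiction.

Inside $U_i'$, replace $u(s)$ by a function $u'(s,y,z)$ that equals $u(s)$ outside a compact subset of $U_i'$ and is negative along the axis $y=z=0$. Call the new field $\xi'$. A forward $\xi'$-orbit that stayed in $U_i$ would have $y=0$ and $z\to0$. Its coordinate $s$ would then eventually decrease at a definite rate, which is impossible. By compactness, every orbit leaves $U_i$ within a bounded time. Outside $\bigcup U_i'$ the field $\xi'=\xi$ decreases $h$ at a definite rate. So an orbit also stays outside $\bigcup U_i'$ only for a bounded time.

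Say that a \emph{visit} begins when an orbit enters some $U_i'$ and ends when it next leaves $U_i$. An orbit segment of duration $t$ in $B$ contains $m+1$ visits, where $m$ is bounded below by an increasing affine function of $t$. Between its last point in $U_i'$ and the start of the next visit, it is a $\xi$-orbit. By $(*)$, the visits follow a path of non-distinguished edges, with labels $g_1,\dots,g_m$. The two ends of the lifted segment are within bounded distance of the first and last visited balls. So the change of $F$ along the segment differs from $\varphi(g_1\cdots g_m)$ by a bounded amount. Positivity of the graph gives \eqref{linear}.
\end{proof}

\begin{cor}\label{stack}
Suppose that an initial segment $W$ of a handle decomposition of $M$ is a union of positive blocks, each attached to the union of the preceding ones. Then $W$ carries a vector field that points inward along $\partial W$ and satisfies \eqref{linear}. If $W=M$, this field is $\varphi$-positive.
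\end{cor}
\begin{proof}
Start with one descending gradient-like field, and modify it in the interior of each block by Proposition \ref{cancel}. An orbit crosses each level between two blocks at most once. So we may add the inequalities for the individual blocks.
\end{proof}

\section{The proof of Theorem \ref{main} (b)}\label{existence}

In this section $n\geqslant7$, $\varphi$ is tame, and $\tau(M,\varphi)=0$. By Corollary \ref{stack}, it is enough to decompose $M$ into positive blocks. We follow the pattern of handle trading in the $s$-cobordism theorem. Where that proof cancels handles, we split off a positive block. We start from a handle decomposition with one $0$-handle and one $n$-handle.

\subsection{The handles of low and high index}

\begin{lm}\label{spheres}
For every $a$, each class in $\pi_2(\wt M)=H_2(\wt M)$ is represented by a sphere in $\{F\geqslant a\}$.
\end{lm}
\begin{proof}
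Let $b$ be given by (T1), and let $z$ be a $2$-cycle in a triangulation. By (T2), $z=\partial x$ for some $x\in\Lambda\otimes C_3(\wt M)$. If $x'$ is a long enough truncation of $x$, then $z-\partial x'=\partial(x-x')$ is a finite cycle in $\{F\geqslant b\}$ homologous to $z$. Represent it by a map of a closed oriented surface into $\{F\geqslant b\}$. By (T1), we can compress the surface to a union of spheres and join these by paths, all within $\{F\geqslant a\}$.
\end{proof}

\begin{prop}\label{low}
Let $k\in\{0,1,2\}$. Let $W$ be an initial segment that is a union of positive blocks. Suppose that $W$ contains all handles of index less than $k$ and none of index greater than $k$, and that $W=\emptyset$ if $k=0$. Then we can insert pairs of handles of indices $k+1$ and $k+2$ so that the $k$-handles outside $W$ and the new $(k+1)$-handles form a positive block attached to $W$.
\end{prop}
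\begin{proof}
Let $p_1,\dots,p_r$ be the $k$-handles outside $W$, and fix lifts $\wt p_i$. Let $X$ be the union of $W$ and the $p_i$. Let $N=\partial X$, and let $N'$ be the level above all the $(k+1)$-handles. Then $M$ is obtained from a collar of $N'$ by attaching handles of index at least $k+2$ on one side, and of index at least $n-k-1\geqslant k+2$ on the other. So
\begin{equation}\label{connected}
\text{the pair }(M,N')\text{ is }(k+1)\text{-connected.}
\end{equation}

Suppose $k=0$, so that $r=1$. Choose $g$ with $\varphi(g)\geqslant\delta+1$. By \eqref{connected}, there is an embedded arc in $N'$ with ends on $\partial p_1$ whose lift runs from $\wt p_1$ to $g\wt p_1$. Apply (H1) to this arc. The new $1$-handle and $p_1$ form a positive block.

Now suppose $k\in\{1,2\}$. We treat the $p_i$ one at a time. Fix a large $a$, and let $b$ be given by (T1).

\emph{Step 1: a sphere in $\wt M$.} The core of $\wt p_i$ has its boundary on the preimage of $\partial W$. Push this boundary forward by the flow of Corollary \ref{stack} until it lies in $\{F\geqslant b\}$. Let $\Delta$ be the union of the core and the track of its boundary. The track lies over $W$.

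By (T1), $\partial\Delta$ bounds a singular $k$-disk $\Delta'$ in $\{F\geqslant a\}$. We can arrange that $\sigma=\Delta\cup\Delta'$ is null-homotopic in $\wt M$. This is automatic for $k=1$. For $k=2$, Lemma \ref{spheres} gives a sphere in $\{F\geqslant b\}$ that represents $-[\sigma]$. We add it to $\Delta'$ along a path in $\{F\geqslant a\}$.

\emph{Step 2: moving the sphere into $N$.} The handles outside $X$ have index greater than $k$. So after a perturbation, the descending gradient flow deforms $\Delta'$ into the preimage of $X$, relative to its boundary. This moves points by a distance bounded independently of $a$. Make $\sigma$ transverse to the cocores of the handles $g\wt p_j$. It meets the cocore of $\wt p_i$ in one point of $\Delta$. All its other intersections lie in $\Delta'$. If $a$ was large enough, they all belong to handles $g\wt p_j$ with $\varphi(g)\geqslant\delta+1$.

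The manifold $X$ consists of handles of index at most $k$, and $2k<n$. After another perturbation, $\sigma$ misses the descending manifolds of all the critical points in $X$. The ascending flow then carries it into the preimage of $N$. The cocores are invariant under this flow. So the intersections with cocores become transverse intersections with belt spheres, with the same labels.

\emph{Step 3: a new handle.} Since $2k<n-1$, we may assume that $\sigma$ projects to an embedded sphere in $N$ that misses the attaching regions of all the $(k+1)$-handles. It then lies in $N'$ as well, and it is null-homotopic there by \eqref{connected}. Homotopic embeddings of $S^k$ in a manifold of dimension $n-1\geqslant2k+2$ are isotopic. So the sphere bounds an embedded $(k+1)$-disk in $N'$. By (H1), we can insert a pair of handles whose $(k+1)$-handle $q_i$ is attached along it. As the sphere lies in $N$, we can attach $q_i$ directly to $X$. We choose the lift $\wt q_i$ that is attached along $\sigma$.

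The $p_i$ and the $q_i$ form a block, which is positive by Lemma \ref{matrices} (a).
\end{proof}

Apply Proposition \ref{low} for $k=0,1,2$ in turn. We obtain an initial segment $W_-$ that is a union of positive blocks. It contains all handles of index at most $2$, and none of index greater than $3$.

Now turn the decomposition upside down and do the same for $-\varphi$. The handles of $W_-$ have dual index at least $n-3\geqslant4$, so $W_-$ is not changed. The inserted handles have dual index at most $4$, hence original index at least $n-4\geqslant3$. By Remark \ref{block facts} (b), we obtain
\[
M=W_-\cup V\cup W_+,
\]
where $W_-$ and $W_+$ are unions of positive blocks, and the cobordism $V$ has handles only of indices $3,\dots,n-3$.

\subsection{The handles of middle index}

The manifold $M$ is obtained from a collar of any level of $V$ by attaching handles of index at least $3$. So these levels are connected and have fundamental group $G$. Let $C_*$ be the handle chain complex of $V$ relative to its lower boundary. By Remark \ref{block facts} (a) and the additivity of torsion, $\Lambda\otimes C_*$ is acyclic and has torsion $\tau(M,\varphi)=0$. These properties persist when we move a positive block from the bottom of $V$ into $W_-$.

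Suppose that the lowest index in $V$ is $k\leqslant n-5$, and let $p_1,\dots,p_r$ be the $k$-handles. By acyclicity, $p_i=\partial x_i$ for some $x_i\in\Lambda\otimes C_{k+1}$. Truncating, we find $x_i'\in C_{k+1}$ with
\[
\partial x_i'=p_i-\sum_jL_{ij}p_j,\qquad v(L)\geqslant\delta+1 .
\]
Use (H1) to insert $r$ trivial pairs of indices $k+1$ and $k+2\leqslant n-3$. Use (H2) to slide the new $(k+1)$-handles $q_i$ over the old ones until $\partial q_i=\partial x_i'$. Then apply (H3). The attaching sphere of $\wt q_i$ now meets the belt sphere of $\wt p_i$ exactly once, and all other intersections have labels in the support of $L$. So the $p_i$ and the $q_i$ form a positive block, which we move into $W_-$.

After repeating this, we may assume that $V$ has handles only of indices $n-4$ and $n-3$.

\subsection{The last block}

The differential of $V$ is now a single matrix $D$ over $\Z G$. It is invertible over $\Lambda$, and its class in $\Wh(G,\varphi)$ is zero. By \eqref{form} and the definition of $K_1$, for some $m$ we have
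\[
D\oplus I_m=E\,U\,(I-L).
\]
Here $E$ is a product of elementary matrices over $\Lambda$, $U$ is diagonal with entries in $\pm G$, and $L$ is positive.

Truncate the off-diagonal entry of each elementary factor of $E$. This gives a product $E'$ of elementary matrices over $\Z G$. By continuity of multiplication,
\[
U^{-1}E'^{-1}(D\oplus I_m)=I-L_1,
\]
where $v(L_1-L)$ is as large as we wish. The left side has entries in $\Z G$. By Lemma \ref{matrices} (b), we may assume that $L_1$ is positive.

Insert $m$ trivial pairs of indices $n-4$ and $n-3$. Realize $E'^{-1}$ by slides of $(n-3)$-handles, and realize $U^{-1}$ by changing their lifts and orientations. The differential becomes $I-L_1$. Since $L_1$ is positive, $1$ is not in the support of any of its diagonal entries. After (H3), the cobordism $V$ is therefore a positive block.

Thus $M$ is a union of positive blocks, and Corollary \ref{stack} completes the proof of Theorem \ref{main} (b). \qed

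\section{The proof of Theorem \ref{main} (a)}\label{necessity}

There is no restriction on $n$ in this section.

\subsection{Tameness}

\begin{lm}\label{push}
Suppose that for each sign there is a homotopy of $M$, starting at the identity, whose lift $H_s$ satisfies $\pm(F(H_1y)-F(y))\geqslant1$ for all $y\in\wt M$. Then $\varphi$ is tame.
\end{lm}
\begin{proof}
We treat the sign $+$. The tracks of $H$ have bounded diameter, so $F(H_sy)\geqslant F(y)-B$ for some constant $B$. Concatenate $m$ copies of the homotopy. The result raises $F$ by at least $m$ at its end, and never lowers $F$ by more than $B$.

A map of $S^0$ or $S^1$ into $\{F\geqslant a+B\}$ bounds a disk in $\wt M$. For large $m$, the concatenated homotopy carries this disk into $\{F\geqslant a\}$, and the track of its boundary stays in $\{F\geqslant a\}$. This proves (T1).

Triangulate $M$. A simplicial approximation of $H_1^m$ on a subdivision induces a chain map $\Phi$ of $C_*(\wt M)$ that is chain homotopic to the identity. The approximation moves each image point within a simplex. So $v(\Phi)\geqslant m-B'$, with $B'$ independent of $m$. For large $m$, the map $I-\Phi$ is invertible over $\Lambda$ by Lemma \ref{matrices}, and it is null-homotopic. This proves (T2).
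\end{proof}

If $M$ has a $\varphi$-positive field, its flow provides both homotopies. So $\varphi$ is tame.

\subsection{The torsion}

Let $\xi$ be a $\varphi$-positive field. We cut $M$ into thin bundles of half-open orbit segments. Each bundle will contribute an acyclic integral complex, and the bundles will be attached to one another along a positive graph.

Choose $B$ such that $|F(y)-F(y')|\leqslant B$ whenever $d(y,y')\leqslant1$. By \eqref{linear}, there is $T$ with
\begin{equation}\label{gain}
F(\psi_Ty)\geqslant F(y)+B+1\qquad(y\in\wt M).
\end{equation}
For every field close enough to $\xi$, the time $T$ map then raises $F$ by at least $1$. So positivity is an open condition. By [G], we may assume that $M$ and $\xi$ are real analytic. We choose $T$ again so that \eqref{gain} holds for this field.

There are a finite disjoint union $\Sigma$ of analytically embedded closed $(n-1)$-cubes transverse to $\xi$, and numbers $0<t_-<t_+$, with the following properties. Every orbit segment of duration $t_+$ meets $\Sigma$, and successive intersections are at least $t_-$ apart in time. To construct $\Sigma$, cover $M$ by finitely many analytic flow boxes and treat them in turn. Each orbit segment of a box meets the cubes already chosen in a finite set. So we can cut the central section of the box into small cubes, and push these to distinct times in the box at which they miss the earlier cubes.

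Triangulate the cubes linearly, with simplices of diameter at most $\eta$ in $M$. For $y$ in $\Sigma$ or its preimage, let $r(y)\in[t_-,t_+]$ be the first return time. For each open simplex $e$ of $\Sigma$, choose a lift $\wt e$ and put
\[
Q_e=\{\psi_ty\mid y\in\wt e,\ 0\leqslant t<r(y)\}.
\]
The sets $gQ_e$ form a locally finite partition of $\wt M$. Their images in $M$ are subanalytic. By the triangulation theorem for subanalytic sets ([H]), $M$ has a triangulation in which each of these images is a union of open simplices. We use it to compute the torsion.

Let $\mathcal G$ be the graph whose vertices are the simplices $e$ of $\Sigma$, with an edge $e\to e'$ labeled $g$ in each of two cases:

(i) $g\wt e'$ is a proper face of $\wt e$;

(ii) $\psi_ty\in g\wt e'$ for some $y$ in the closure of $\wt e$ and some $t\in[t_-,t_+]$.

\begin{lm}\label{graph}
If $\eta$ is small enough, then $\mathcal G$ is positive.
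\end{lm}
\begin{proof}
A path has at most $n-1$ consecutive edges of type (i). So a path of length $m$ has at least $m/n-1$ edges of type (ii). These give a chain of orbit segments in $\wt M$, each of duration at least $t_-$, separated by jumps of size at most $\eta$. In any time interval of length $T$ there are at most $T/t_-+1$ jumps. If $\eta$ is small, the chain stays within distance $1$ of a true orbit during this interval. By \eqref{gain}, $F$ then increases by at least $1$ over the interval. So the total increase of $F$ is at least $cm-C$ for suitable constants $c>0$ and $C$. This increase differs from $\varphi(g_1\cdots g_m)$ by a bounded amount.
\end{proof}

We fix such an $\eta$.

\begin{lm}\label{pieces}
(a) The closure of $Q_e$ is contained in the union of $Q_e$ and the sets $gQ_{e'}$, where $e\to e'$ runs over the edges of $\mathcal G$ leaving $e$ and $g$ is the label.

(b) The open simplices in $Q_e$, with the incidence numbers among themselves, form an acyclic finite complex over $\Z$.
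\end{lm}
\begin{proof}
(a) A point of the closure has the form $\psi_ty$, with $y$ in the closure of $\wt e$ and $0\leqslant t\leqslant t_+$. Let $t'\in[0,t]$ be the last time at which this orbit segment meets the preimage of $\Sigma$. If $t'>0$, we have an edge of type (ii). If $t'=0$, then either $y\in\wt e$ and the point lies in $Q_e$, or we have an edge of type (i).

(b) Let $Y$ be the union of the sets $gQ_{e'}$ reached from $Q_e$ by nonempty paths of $\mathcal G$. By Lemma \ref{graph}, $Y$ is disjoint from $Q_e$. By (a), both $Y$ and $Y\cup Q_e$ are subcomplexes. The complex in question is $C_*(Y\cup Q_e,Y)$, and its dual computes the compactly supported cohomology $H^*_c(Q_e;\Z)$.

Let $Z=\{(y,t)\in\wt e\times[0,\infty)\mid t<r(y)\}$. This is open in $\wt e\times[0,\infty)$, since $r$ is lower semicontinuous. The flow gives a continuous bijection $Z\to Q_e$, and we check that its inverse is continuous. Suppose $\psi_{t_j}y_j\to\psi_ty$, with $(y_j,t_j)$ and $(y,t)$ in $Z$. Let $(y',t')$ be a limit point of the $(y_j,t_j)$. Then $\psi_{t'}y'=\psi_ty$. As $y$ is the last intersection with the preimage of $\Sigma$ at or before this point, $t'\geqslant t$. If $t'>t$, there is an edge $e\to e$ labeled $1$, contrary to Lemma \ref{graph}. So $(y',t')=(y,t)$, and $Z\to Q_e$ is a homeomorphism.

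The fibers of the projection $Z\to\wt e$ are half-open intervals, which have no compactly supported cohomology. The Leray spectral sequence with compact supports gives $H_c^*(Z;\Z)=0$.
\end{proof}

The simplices in the sets $Q_e$ form a $\Z G$-basis of $C_*(\wt M)$. By Lemma \ref{pieces} (b), an integral change of basis turns the complex of each $Q_e$ into a sum of complexes $\Z\xrightarrow{1}\Z$. Such a change does not affect the torsion in $\Wh(G,\varphi)$. Let $B_j$ be spanned by the sources of these summands in degree $j$, and $A_j$ by the targets in degree $j$.

By Lemma \ref{pieces} (a), the component $B_j\to A_{j-1}$ of the differential is $I-L_j$, where every edge of the graph of $L_j$ lies over an edge of $\mathcal G$ with the same label. So $L_j$ is positive. Lemma \ref{elimination} gives $\tau(M,\varphi)=0$, which completes the proof of Theorem \ref{main} (a). \qed

\section{Slitherings constructed from positive flows}\label{slitherings}

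Let $\rho:G\to\HH$ be a homomorphism and let $\varphi=\operatorname{rot}\circ\rho$. Recall that $|\rho(g)x-x-\varphi(g)|\leqslant1$ for all $g$ and $x$. So every continuous $\rho$-equivariant function $\wt M\to\R$ is a height function for $\varphi$. If $\varphi=0$, every such function is bounded, and there is no slithering. We assume $\varphi\neq0$ from now on.

For $y\in\wt M$, put
\[
\theta_y(x)=\sum_g\beta(g^{-1}y)\,\rho(g)^{-1}(x).
\]
Then $\theta_y\in\HH$ depends continuously on $y$, and $\theta_{gy}\circ\rho(g)=\theta_y$. The functions
\[
h_s(y)=\theta_y^{-1}(s),\qquad s\in\R,
\]
are therefore $\rho$-equivariant. They are jointly continuous in $(s,y)$ and strictly increasing in $s$.

For a homomorphism, one passes from a positive flow to a fibration by averaging along orbits ([Sc]). Averages do not commute with $\rho$, so we take a maximum instead.

\begin{prop}\label{section}
$M$ has a regulated slithering with holonomy $\rho$ if and only if it has a $\varphi$-positive vector field.
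\end{prop}
\begin{proof}
Suppose that $f$ is a regulated slithering. Each $y$ has a time $t>0$ with $f(\psi_ty)>f(y)+1$. This condition is open and $G$-invariant, because $\rho$ commutes with the unit translation. By compactness and monotonicity, one $t$ works for all $y$. Hence the field is $\varphi$-positive.

Conversely, given a $\varphi$-positive field, choose $T>0$ with $h_{-1}(\psi_Ty)>h_0(y)$ for all $y$. Define
\[
f(y)=\max_{0\leqslant t\leqslant T}h_{-t/T}(\psi_ty).
\]
This function is continuous and $\rho$-equivariant. By the choice of $T$, the maximum is attained at some $t_0>0$. For $0<\varepsilon\leqslant t_0$,
\[
f(\psi_\varepsilon y)\geqslant h_{-(t_0-\varepsilon)/T}(\psi_{t_0}y)>h_{-t_0/T}(\psi_{t_0}y)=f(y).
\]
So $f$ is strictly increasing along orbits. Since $f$ is a height function, \eqref{linear} shows that it maps each orbit onto $\R$.

Each orbit thus meets $S=f^{-1}(0)$ exactly once, and the time needed to reach $S$ is a continuous function on $\wt M$. In a flow box, $S$ is the graph of a continuous function on a transversal, so $S$ is a topological manifold. Projection along orbits, together with $f$, gives a homeomorphism $\wt M\to S\times\R$. Hence $f$ is a regulated slithering.
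\end{proof}

\begin{proof}[The proof of Theorem \ref{slither}]
Part (a) follows from Theorem \ref{main} and Proposition \ref{section}.

For (b), let $f$ be a slithering. The functions
\[
f_s(y)=\theta_y^{-1}\big(\theta_y(f(y))\pm s\big),\qquad 0\leqslant s\leqslant1,
\]
form an equivariant homotopy from $f$ to $f\pm1$. Since $f$ is a bundle projection, we can lift this to a homotopy $H_s$ of $\wt M$ with $H_0$ the identity and $f\circ H_s=f_s$. We construct the lift by induction over the skeleta, on one cell in each $G$-orbit, and extend it equivariantly. Lemma \ref{push}, with $F=f$, shows that $\varphi$ is tame.

For (c), give $S^k$ the cell structure with two cells. The chain complex of $\wt M\times S^k$ is the direct sum of $C_*(\wt M)$ and a copy shifted by $k$. As $S^k$ is simply connected, it follows that $\varphi$ is tame on $M\times S^k$ if and only if it is tame on $M$. In that case, since $k$ is odd,
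\[
\tau(M\times S^k,\varphi)=\tau(M,\varphi)-\tau(M,\varphi)=0 .
\]
Now apply (a) and (b) to $M\times S^k$.
\end{proof}

\end{document}
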